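\documentclass[11pt,a4paper,oneside,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}{Question}[section]
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\title[Uniqueness in the linearized Calder\'on problem]{A short proof of uniqueness in the linearized Calder\'on problem on transversally anisotropic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that products of pairs of harmonic functions span a dense subspace of $L^1$ on every transversally anisotropic manifold. This contains the theorem of Dos Santos Ferreira, Kurylev, Lassas, Liimatainen and Salo on the recovery of transversal singularities in the linearized Calder\'on problem, and it removes their hypothesis on geodesics. The proof uses separation of variables, the Paley--Wiener--Schwartz theorem and finite speed of propagation for the transversal wave equation.
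\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

The anisotropic Calder\'on problem asks whether the Cauchy data of harmonic functions determine the metric of a compact Riemannian manifold with boundary, up to the natural gauge. In dimensions $n \geq 3$ a positive answer has long been known for real-analytic metrics \cite{LeU, LaU}. For smooth metrics in a fixed conformal class, uniqueness was proved in \cite{DKSaU, DKLS} on manifolds conformal to a subdomain of a cylinder $\R \times M_0$, provided that $M_0$ is simple or, more generally, has an injective geodesic X-ray transform.

Dos Santos Ferreira, Kurylev, Lassas, Liimatainen and Salo \cite{DKLLS} found a way around the X-ray transform for the linearized problem on subdomains of cylinders. They showed that an invisible perturbation has no transversal singularities at covectors satisfying a condition on pairs of geodesics. Their proof combines a Carleman estimate, smooth families of Gaussian beams and an FBI type transform. We give a much shorter argument that needs none of these tools. It shows that the perturbation is zero, with no condition on $M_0$.

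To formulate the problem, let $(M,g)$ be a compact Riemannian manifold with smooth boundary, and let $\Lambda_q$ be the Dirichlet-to-Neumann map of $-\Delta_g + q$. The derivative of $q \mapsto \Lambda_q$ at $q=0$, in the direction $f \in L^\infty(M)$, is the bilinear form that sends the boundary values of two harmonic functions to $\int_M f u_1 u_2 \,dV$. The linearized problem is therefore the following.

\begin{question} \label{question_main}
Is $f=0$ the only function in $L^\infty(M)$ for which
\begin{equation} \label{orthogonality}
\int_M f u_1 u_2 \,dV = 0 \quad \text{whenever } u_1, u_2 \in H^1(M) \text{ and } \Delta_g u_1 = \Delta_g u_2 = 0\,?
\end{equation}
\end{question}

By duality, this asks whether the products $u_1 u_2$ span a dense subspace of $L^1(M)$. The answer is positive for Euclidean domains \cite{C}, for surfaces \cite{GT}, and in the geometries of \cite{DKSaU, DKLS} mentioned above. We consider the same manifolds as \cite{DKLLS}.

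\begin{definition}
A compact manifold $(M,g)$ of dimension $n \geq 3$ with smooth boundary is \emph{transversally anisotropic} if it is contained in a cylinder $\R \times M_0$ and $g = dx_1^2 + g_0$. Here the \emph{transversal manifold} $(M_0,g_0)$ is an arbitrary compact Riemannian manifold of dimension $n-1$, whose boundary is smooth and may be empty.
\end{definition}

Our result answers Question \ref{question_main} on all such manifolds.

\begin{thm} \label{thm_main}
If $(M,g)$ is transversally anisotropic and $f \in L^\infty(M)$ satisfies \eqref{orthogonality}, then $f = 0$.
\end{thm}

Points of the cylinder are denoted by $(x_1,x')$. We set $f=0$ outside $M$, fix $R>0$ such that $\abs{x_1} \leq R$ on $M$, and put
\[
\hat f(\lambda,x') = \int_{-R}^{R} e^{-i\lambda x_1} f(x_1,x') \,dx_1, \qquad \lambda \in \C.
\]
Theorem \ref{thm_main} has the following immediate consequence.

\begin{cor} \label{cor_wf}
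Under the assumptions of Theorem \ref{thm_main}, the wave front set $WF(\hat f(\lambda,\,\cdot\,))$ is empty for every $\lambda \in \C$.
\end{cor}

\begin{remark}
The main theorem of \cite{DKLLS}, Theorem 1.1 there, has the same assumptions. It asserts that $(z_0,\xi_0) \notin WF(\hat f(\lambda,\,\cdot\,))$ for every $\lambda \in \C$, provided that each covector near $(z_0,\xi_0)$ is \emph{generated by an admissible pair of geodesics}. For a covector $(z,\xi)$ this means that there are unit speed geodesics $\gamma_1,\gamma_2$ in $M_0$, joining boundary points through the interior and nontangential at their ends, which meet only at $\gamma_1(0)=\gamma_2(0)=z$ and satisfy $\dot\gamma_1(0)+\dot\gamma_2(0)=t_0\xi$ with $0<t_0<2$. Corollary \ref{cor_wf} gives the same conclusion at every covector.
\end{remark}

The proof goes as follows. Let $S(t) = \sin(t\sqrt{-\Delta_{g_0}})/\sqrt{-\Delta_{g_0}}$ be the wave propagator on $M_0$ with Dirichlet boundary condition. For real $\lambda \neq 0$ we study the compact operator
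\begin{equation} \label{def_K}
K(\lambda) = \abs{\lambda}^3 \int_0^\infty e^{-\abs{\lambda} t} S(t) \,\hat f(\lambda,\,\cdot\,)\, S(t) \,dt
\end{equation}
on $L^2(M_0)$, where $\hat f(\lambda,\,\cdot\,)$ acts by multiplication. The point is that $\lambda$ serves both as the frequency in $x_1$ and as the rate of damping in $t$. This gives two facts about the function $\lambda \mapsto (K(\lambda)v,w)$.
\begin{itemize}
\item It is the Fourier transform of a distribution supported in $[-R,R]$. Indeed, when $v$ and $w$ are eigenfunctions the time integral is a rational function of $\lambda$, and \eqref{orthogonality} cancels all of its poles.
\item It decays exponentially if $v$ and $w$ have disjoint supports, since the two waves need a positive time to meet.
\end{itemize}
Only the zero function has both properties, so $K(\lambda)$ is a local operator. A compact local operator is zero, and $K(\lambda)=0$ forces $\hat f(\lambda,\,\cdot\,)=0$.

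Several ingredients have precedents. The Fourier variable of $x_1$ already appears as a damping rate in the attenuated ray transforms of \cite{DKSaU, DKLS}, and \eqref{def_K} may be seen as an analogue of those transforms with exact waves in place of geodesics. Transversal eigenfunctions and the transversal wave equation were used in \cite{DKLS} for coefficients independent of $x_1$ on an infinite cylinder. Exploiting finite propagation speed in functions of the Laplacian is the method of \cite{CGT}. Cancelling poles to obtain an entire function, which must then vanish because of its growth, is a classical device in one-dimensional inverse spectral theory \cite{Le, Be}.

We end with other work on Question \ref{question_main}. The closest result is due to Krupchyk, Liimatainen and Salo \cite{KLS}. They refined the method of \cite{DKLLS} with exponentially accurate quasimodes, and obtained $f=0$ when $M_0$ is connected and real-analytic and all of its unit covectors are generated by admissible pairs. Busch, Liimatainen and Uhlmann \cite{BLU} recently treated general real-analytic manifolds with an analytic boundary patch. Certain K\"ahler manifolds are covered by \cite{GST, LS}, and products of \emph{four} harmonic functions were shown to be complete on transversally anisotropic manifolds in \cite{LLLS}. Uniqueness in the nonlinear problem for smooth metrics has been announced in \cite{O}, but as noted in \cite{BLU}, that approach does not appear to give density of products. To our knowledge Theorem \ref{thm_main} is new. Its proof uses none of these results.

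In Section \ref{sec_waves} we compute the matrix of $K(\lambda)$. Section \ref{sec_separated} contains the only use of the hypothesis \eqref{orthogonality}, and Section \ref{sec_recovery} completes the proof of Theorem \ref{thm_main}. The appendix recalls the energy argument for finite propagation speed.

\section{Transversal waves} \label{sec_waves}

We write $(\,\cdot\,,\,\cdot\,)$ and $\norm{\,\cdot\,}$ for the inner product and norm of $L^2(M_0)$, and use $\norm{\,\cdot\,}$ also for the operator norm. Fix an orthonormal basis of real eigenfunctions $\phi_j \in C^\infty(M_0)$,
\[
-\Delta_{g_0} \phi_j = \omega_j^2 \phi_j, \qquad \phi_j|_{\p M_0} = 0, \qquad 0 \leq \omega_j \to \infty.
\]
The value $\omega_j=0$ occurs only if some component of $M_0$ has no boundary. For $t \geq 0$ the propagator is given by
\[
S(t)\phi_j = s_j(t) \phi_j, \qquad s_j(t) = \frac{\sin (\omega_j t)}{\omega_j},
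\]
with $s_j(t)=t$ if $\omega_j=0$. Since $s_j(0)=0$ and $\abs{s_j'} \leq 1$, the self-adjoint operators $S(t)$ are norm continuous in $t$ and satisfy $\norm{S(t)} \leq t$. They are compact because $s_j(t) \to 0$ as $j \to \infty$.

We need only the following weak form of finite propagation speed. The standard proof is given in the appendix.

\begin{lemma} \label{lemma_speed}
If $v, w \in L^2(M_0)$ vanish outside two disjoint compact sets, then there is $\delta>0$ such that $(S(t)v)(S(t)w) = 0$ almost everywhere in $M_0$ for $0 \leq t < \delta$.
\end{lemma}

Put $C_f = 2R \norm{f}_{L^\infty}$, so that $\abs{\hat f(\lambda,x')} \leq C_f e^{R \abs{\operatorname{Im} \lambda}}$. The functions
\[
F_{jk}(\lambda) = (\hat f(\lambda,\,\cdot\,)\phi_j,\phi_k) = \int_M f e^{-i\lambda x_1} \phi_j \phi_k \,dV
\]
are entire and obey the same bound.

\begin{lemma} \label{lemma_matrix}
For real $\lambda \neq 0$, formula \eqref{def_K} defines a compact operator with $\norm{K(\lambda)} \leq 2C_f$. Its matrix is $(K(\lambda)\phi_j,\phi_k) = r_{jk}(\lambda) F_{jk}(\lambda)$, where
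\begin{equation} \label{def_r}
r_{jk}(\lambda) = \frac{2\lambda^4}{\big(\lambda^2+(\omega_j-\omega_k)^2\big)\big(\lambda^2+(\omega_j+\omega_k)^2\big)}.
\end{equation}
\end{lemma}

\begin{proof}
The integrand in \eqref{def_K} is compact, norm continuous in $t$, and of norm at most $C_f t^2 e^{-\abs{\lambda}t}$. Hence the integral converges in norm to a compact operator, and $\norm{K(\lambda)} \leq 2C_f$. Since $S(t)$ is diagonal,
\[
(K(\lambda)\phi_j,\phi_k) = F_{jk}(\lambda) \,\abs{\lambda}^3 \int_0^\infty e^{-\abs{\lambda}t} s_j(t) s_k(t) \,dt.
\]
For $a,b>0$, the identity $2 \sin at \sin bt = \cos (a-b)t - \cos (a+b)t$ gives
\begin{align*}
\int_0^\infty e^{-\abs{\lambda} t} \,\frac{\sin at}{a} \,\frac{\sin bt}{b} \,dt
&= \frac{1}{2ab} \left( \frac{\abs{\lambda}}{\lambda^2+(a-b)^2} - \frac{\abs{\lambda}}{\lambda^2+(a+b)^2} \right) \\
&= \frac{2\abs{\lambda}}{(\lambda^2+(a-b)^2)(\lambda^2+(a+b)^2)}.
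\end{align*}
The cases $a=0$ or $b=0$ follow by dominated convergence. This proves \eqref{def_r}.
\end{proof}

\section{Separated harmonic functions} \label{sec_separated}

From now on $f$ satisfies \eqref{orthogonality}. We use the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{H} in the following form: an entire function bounded by $Ce^{R\abs{\operatorname{Im}\lambda}}$ is the Fourier transform of a distribution supported in $[-R,R]$.

\begin{prop} \label{prop_support}
For all $v,w \in L^2(M_0)$, the function $\Phi_{v,w}(\lambda) = (K(\lambda)v,w)$ extends to a bounded continuous function on $\R$ whose inverse Fourier transform is supported in $[-R,R]$.
\end{prop}

\begin{proof}
First let $v=\phi_j$ and $w=\phi_k$, so that $\Phi_{v,w} = r_{jk}F_{jk}$. The functions
\[
u_1 = e^{\pm\omega_j x_1} \phi_j(x'), \qquad u_2 = e^{\pm\omega_k x_1} \phi_k(x')
\]
are smooth and harmonic on the whole cylinder. Inserting them in \eqref{orthogonality} gives
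\begin{equation} \label{zeros}
F_{jk}\big(i(\pm\omega_j\pm\omega_k)\big) = 0 \quad \text{for all four choices of signs.}
\end{equation}
By \eqref{def_r}, the poles of $r_{jk}$ are the nonzero numbers among $i(\pm\omega_j\pm\omega_k)$. If $\omega_j,\omega_k>0$, these poles are simple and are cancelled by \eqref{zeros}. If $\omega_j=\omega_k=0$, there are no poles. If exactly one of the two frequencies vanishes, say $\omega_k=0$, there are double poles at $\pm i\omega_j$. In that case $u_2 = x_1\phi_k$ is harmonic as well, and \eqref{orthogonality} gives $F_{jk}'(\pm i\omega_j)=0$ in addition to \eqref{zeros}.

Thus $r_{jk}F_{jk}$ is always entire. As $r_{jk}$ is bounded outside a disc, we have $\abs{r_{jk}F_{jk}} \leq C_{jk} e^{R\abs{\operatorname{Im}\lambda}}$ on $\C$. The Paley--Wiener--Schwartz theorem proves the claim for eigenfunctions, and hence for finite linear combinations of them.

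For general $v$ and $w$, let $v_N$ and $w_N$ be the partial sums of their eigenfunction expansions. Since $\norm{K(\lambda)} \leq 2C_f$ independently of $\lambda$, the functions $\Phi_{v_N,w_N}$ converge uniformly on $\R$ to a bounded continuous extension of $\Phi_{v,w}$. Their inverse Fourier transforms then converge as tempered distributions, so the limit is supported in $[-R,R]$.
\end{proof}

\section{Recovery of the perturbation} \label{sec_recovery}

We now combine Proposition \ref{prop_support} with finite propagation speed. Call a bounded operator $K$ on $L^2(M_0)$ \emph{local} if $(Kv,w)=0$ whenever $v$ and $w$ vanish outside two disjoint compact sets.

\begin{prop} \label{prop_local}
The operator $K(\lambda)$ is local for every real $\lambda \neq 0$.
\end{prop}

\begin{proof}
Let $v$, $w$ and $\delta$ be as in Lemma \ref{lemma_speed}. Then $(\hat f(\lambda,\,\cdot\,)S(t)v, S(t)w) = 0$ for $t<\delta$. Consequently, with $C$ independent of $\lambda$,
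\[
\abs{\Phi_{v,w}(\lambda)} \leq C_f \norm{v} \norm{w} \,\abs{\lambda}^3 \int_\delta^\infty t^2 e^{-\abs{\lambda}t} \,dt
= C_f \norm{v}\norm{w} \int_{\delta\abs{\lambda}}^\infty s^2 e^{-s} \,ds \leq C e^{-\delta\abs{\lambda}/2}.
\]
The inverse Fourier transform
\[
\frac{1}{2\pi} \int_{\R} e^{i\lambda x_1} \Phi_{v,w}(\lambda) \,d\lambda
\]
is therefore holomorphic in the strip $\abs{\operatorname{Im} x_1} < \delta/2$. By Proposition \ref{prop_support} it vanishes for real $x_1>R$, so it vanishes identically. Since $\Phi_{v,w}$ is continuous, $\Phi_{v,w}(\lambda)=0$ for every real $\lambda$.
\end{proof}

The last ingredient is a standard fact from operator theory.

\begin{lemma} \label{lemma_compact}
A compact local operator $K$ on $L^2(M_0)$ is zero.
\end{lemma}

\begin{proof}
Let $E \subset M_0$ be a Borel set and let $P$ be multiplication by $\one_E$. Exhausting $E$ and its complement by compact sets, up to null sets, we get $(I-P)KP = 0$ and $PK(I-P)=0$. Hence $KP=PK$. Applied to the constant function $1$, this says that
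\[
K\one_E = \kappa \one_E, \qquad \text{where } \kappa = K1.
\]
If $\kappa \neq 0$, then $\abs{\kappa} \geq c>0$ on a set of positive measure. As the Riemannian measure has no atoms, this set contains disjoint subsets $E_1,E_2,\ldots$ of positive measure. The functions $e_l = \one_{E_l}/\norm{\one_{E_l}}$ are orthonormal and $\norm{Ke_l} \geq c$, which contradicts compactness. Thus $\kappa=0$, so $K$ annihilates all simple functions and $K=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\lambda \neq 0$ be real. The operator $K(\lambda)$ is compact by Lemma \ref{lemma_matrix} and local by Proposition \ref{prop_local}, so it is zero by Lemma \ref{lemma_compact}. Since $r_{jk}(\lambda)>0$, Lemma \ref{lemma_matrix} gives $F_{jk}(\lambda)=0$ for all $j$ and $k$.

Now $F_{jk}$ is the Fourier transform of $x_1 \mapsto (f(x_1,\,\cdot\,)\phi_j,\phi_k)$. Hence, for almost every $x_1$, all matrix entries of the operator of multiplication by $f(x_1,\,\cdot\,)$ vanish. It follows that $f=0$ almost everywhere.
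\end{proof}

\begin{remark}
The proof also covers metrics $g = c(x')(dx_1^2+g_0)$ with $c$ smooth and positive on $M_0$. In this case $\Delta_g = c^{-1}(\p_{x_1}^2+L)$ and $dV = c \,dx_1 \,d\mu$, where
\[
Lv = c^{1-n/2} \operatorname{div}_{g_0} (c^{n/2-1} \nabla v), \qquad d\mu = c^{n/2-1} \,dV_{g_0}.
\]
One replaces $\Delta_{g_0}$, $dV_{g_0}$ and $f$ by $L$, $d\mu$ and $cf$ throughout. The argument does not apply when $c$ depends on $x_1$, since the variables need not separate.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lemma_speed}]
Multiplying a cutoff function by a small constant, we find $\delta>0$ and a real $\rho \in C^\infty(M_0)$ with $\abs{\nabla\rho} \leq 1$, which equals $0$ on the compact set carrying $v$ and $2\delta$ on the one carrying $w$. Put $\chi(s) = \max(s,0)^2$.

If $h$ is a finite linear combination of eigenfunctions, then $U(t)=S(t)h$ is a smooth solution of the wave equation with $U|_{\p M_0}=0$, $U(0)=0$ and $\p_t U(0)=h$. Its energy density $e = \abs{\p_t U}^2+\abs{\nabla U}^2$ satisfies $\p_t e = 2 \operatorname{Re} \operatorname{div}(\overline{\p_t U} \,\nabla U)$. Integration by parts gives
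\[
\frac{d}{dt} \int_{M_0} \chi(\rho-t) \,e \,dV_{g_0}
= -\int_{M_0} \chi'(\rho-t) \Big( e + 2\operatorname{Re} \big( \overline{\p_t U} \,\langle \nabla\rho,\nabla U \rangle \big) \Big) \,dV_{g_0} \leq 0.
\]
Therefore, for $t \geq 0$,
\[
\int_{M_0} \chi(\rho-t) \abs{S'(t)h}^2 \,dV_{g_0} \leq \int_{M_0} \chi(\rho) \abs{h}^2 \,dV_{g_0}.
\]
The operator $S'(t) = \cos(t\sqrt{-\Delta_{g_0}})$ is bounded, so this inequality extends to all $h \in L^2(M_0)$. For $h=v$ the right hand side is zero. Thus $S'(t)v$ vanishes on $\{\rho>t\}$, and so does $S(t)v = \int_0^t S'(\tau)v \,d\tau$. The same argument with $2\delta-\rho$ in place of $\rho$ shows that $S(t)w$ vanishes on $\{\rho<2\delta-t\}$. For $t<\delta$ these two sets cover $M_0$.
\end{proof}

\end{document}
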